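\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Symplectic spheres bound open balls}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We prove a Schoenflies theorem for symplectic vector spaces of
  dimension at least four. A symplectic embedding of the boundary of a
  star-shaped domain extends to a bi-Lipschitz homeomorphism of the whole
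  space that is a symplectomorphism away from one prescribed boundary
  point. As a consequence, packing problems for any number of such
  boundaries, nested or not, are equivalent to packing problems for the
  domains. For round spheres in a ball of dimension at least six this
  gives necessary and sufficient inequalities. Moreover, we extend
  Gromov's packing inequality to hypersurfaces of arbitrary shape, and we
  show that the relative spherical Gromov radius of every Lagrangian
  torus is finite.
\end{abstract}

\subjclass[2020]{53D35, 57R17, 57R40}

\maketitle


\section{Introduction\label{intro}}

Throughout, $n\geq2$, and all symplectic manifolds have dimension $2n$.
On $\R^{2n}$ we use the forms
\[
\omega_0=\rmd\mathbf{x}\wedge\rmd\mathbf{y},
\qquad
\lambda_0=\tfrac12(\mathbf{x}\,\rmd\mathbf{y}-\mathbf{y}\,\rmd\mathbf{x}).
\]
We write $B_r$ for the open ball of radius $r$ and $S_r$ for its
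boundary. A {\bf domain} is a compact smooth submanifold of codimension
zero. A {\bf symplectic embedding} of a compact subset of $\R^{2n}$ is
understood to be defined on a neighbourhood, which we shrink when
convenient. A closed connected hypersurface in $\R^{2n}$ bounds a unique
domain, its {\bf inside}.

By Gromov's packing inequality \cite[0.3.B]{grom85}, disjoint symplectic
images of $B_{r_1}$ and $B_{r_2}$ in $B_R$ exist only if
$r_1^2+r_2^2\leq R^2$. Answering a question of Ziltener, Zehmisch
\cite[Theorem 1.1]{zeh13} showed by neck stretching that the boundary
spheres alone carry this obstruction. If $S_{r_1}\sqcup S_{r_2}$ embeds
symplectically into $B_R$ with disjoint insides, then $r_1^2+r_2^2<R^2$.
Non-squeezing for a single sphere had been proved in
\cite{geizeh12,swozil12}.

In dimension four such results reduce to results on balls, since by
\cite[0.3.C]{grom85} every symplectic embedding of $S_r$ into $\R^4$
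extends over the ball. In higher dimensions the inside of the image is
diffeomorphic to a ball by the Eliashberg--Floer--McDuff theorem
\cite{mcd91}, and it has the volume of $B_r$, see \cite{zehzil13}. To our
knowledge its symplectic type has not been determined.

We show that the reduction to balls is possible in every dimension. The
number of spheres and the target are arbitrary, the spheres need not be
round, and their insides need not be disjoint. A domain
$X\subset\R^{2n}$ is {\bf star-shaped} if $0\in\Int X$ and each ray from
$0$ meets $\partial X$ exactly once and transversely.

Consider disjoint closed connected hypersurfaces with insides
$W_1,\ldots,W_k$. Any two insides are disjoint or nested, and we number
them such that $W_i\subset\Int W_j$ implies $i>j$. For $j\geq1$ let $C_j$
be the set of those $i$ for which $W_j$ is the smallest inside that
properly contains $W_i$. Let $C_0$ be the set of the remaining indices.
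This gives a partition
\[
\{1,\ldots,k\}=C_0\sqcup\ldots\sqcup C_k,
\qquad
C_j\subset\{j+1,\ldots,k\},
\]
in which empty sets are allowed. We call any such partition a
{\bf nesting pattern}. The following is proved in Section \ref{prfpack}.

\begin{thm}
  \label{packing}
  Let $X_1,\ldots,X_k$ be star-shaped domains with interiors
  $V_1,\ldots,V_k$, let $V_0\subset\R^{2n}$ be open, and let
  $C_0,\ldots,C_k$ be a nesting pattern. The following are equivalent.
  \begin{enumerate}
  \item[(i)] There is a symplectic embedding of
    $\partial X_1\sqcup\ldots\sqcup\partial X_k$ into $\R^{2n}$ with this
    nesting pattern such that all insides lie in $V_0$.
  \item[(ii)] For each $j=0,\ldots,k$ the disjoint union
    $\bigsqcup_{i\in C_j}X_i$ embeds symplectically into $V_j$.
  \end{enumerate}
\end{thm}

The ball packing problem for $n\geq3$ was recently solved in
\cite[Theorem 1.1]{openai26}, confirming a conjecture of Siegel and Yao
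\cite{sieyao}. Closed balls of radii $r_1,\ldots,r_k$ embed
symplectically and disjointly into $B_R$ if and only if
\begin{equation}
  \label{ballcrit}
  r_1^{2n}+\ldots+r_k^{2n}<R^{2n}
  \qquad\text{and}\qquad
  r_i^2+r_l^2<R^2\quad\text{for }i\neq l.
\end{equation}
Combined with Theorem \ref{packing}, this settles the packing problem for
round spheres.

\begin{cor}
  \label{round}
  Let $n\geq3$. The union $S_{r_1}\sqcup\ldots\sqcup S_{r_k}$ embeds
  symplectically into $B_{r_0}$ with nesting pattern $C_0,\ldots,C_k$ if
  and only if for each $j=0,\ldots,k$
  \[
  \sum_{i\in C_j}r_i^{2n}<r_j^{2n}
  \qquad\text{and}\qquad
  r_i^2+r_l^2<r_j^2\quad\text{for all distinct }i,l\in C_j.
  \]
\end{cor}

Zehmisch's inequality is the necessary condition for $k=2$ and
$C_0=\{1,2\}$.

Theorem \ref{packing} rests on a symplectic version of the Schoenflies
theorem, which we prove in Section \ref{prfschoen}.

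\begin{thm}
  \label{schoenflies}
  Let $X$ be a star-shaped domain, let $\varphi$ be a symplectic
  embedding of $\partial X$ into $\R^{2n}$, and let $p\in\partial X$.
  There is a compactly supported bi-Lipschitz homeomorphism $\Phi$ of
  $\R^{2n}$ with the following properties.
  \begin{enumerate}
  \item[(i)] $\Phi=\varphi$ on $\partial X$ and on a neighbourhood of
    $\partial X\setminus\{p\}$.
  \item[(ii)] $\Phi$ restricts to a symplectomorphism
    $\R^{2n}\setminus\{p\}\ra\R^{2n}\setminus\{\varphi(p)\}$.
  \item[(iii)] $\Phi$ is a uniform limit of compactly supported
    symplectomorphisms.
  \end{enumerate}
  In particular, the bounded component of
  $\R^{2n}\setminus\varphi(\partial X)$ is symplectomorphic to $\Int X$,
  and the unbounded component is symplectomorphic to
  $\R^{2n}\setminus X$.
\end{thm}

For example, suppose that the boundaries of two star-shaped domains are
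related by a diffeomorphism that preserves the restriction of
$\lambda_0$. Its homogeneous extension is symplectic, so the two
interiors are symplectomorphic.

The proof uses no holomorphic curves. It adapts Mazur's argument
\cite{mazur59} for the topological Schoenflies theorem, and Liouville
flows supply the shrinking that this argument requires. Other symplectic
uses of Mazur's method can be found in \cite{courte14,eoy21}. We do not
decide whether $\Phi$ can be chosen smooth at $p$ when $n\geq3$, see
Section \ref{point}.

For packings of $B_R$ with disjoint insides, no assumption on the shape
of the hypersurfaces is needed. In contrast to \cite[Section 2]{zeh13},
they need not be of contact type. The {\bf Gromov radius} $c_B(V)$ of a
symplectic manifold $V$ is the supremum of all $\pi r^2$ such that $B_r$
embeds symplectically into $V$. Section \ref{shape} contains the proof of
the next result.

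\begin{thm}
  \label{anyshape}
  Let $X_1,\ldots,X_k\subset\R^{2n}$ be domains with connected
  boundaries. Suppose that $\partial X_1\sqcup\ldots\sqcup\partial X_k$
  embeds symplectically into $B_R$ with pairwise disjoint insides. Then
  every finite disjoint union of closed balls that embeds symplectically
  into $\Int X_1\sqcup\ldots\sqcup\Int X_k$ also embeds symplectically
  into $B_R$. Moreover,
  \[
  c_B(\Int X_i)+c_B(\Int X_l)<\pi R^2\qquad\text{for }i\neq l.
  \]
\end{thm}

Finally, let $L\subset\R^{2n}$ be a closed connected Lagrangian
submanifold. A symplectic embedding $\varphi\co U\ra\R^{2n}$ of an open
set $U\subset\R^{2n}$ is {\bf relative to} $L$ if
$\varphi^{-1}(L)=U\cap\R^n$, where $\R^n=\{\mathbf y=0\}$. The supremum
of $\pi r^2$ over all relative embeddings of $B_r$ is the
{\bf relative Gromov radius} $c_B(L)$ of Barraud and Cornea
\cite{barcor07}. With neighbourhoods of $S_r$ in place of $B_r$ one
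obtains the {\bf relative spherical Gromov radius} $s(L)\geq c_B(L)$. For
monotone tori Zehmisch proved that $s(L)$ is finite, and that it equals
$c_B(L)$ if $n=2$, see \cite[Theorem 1.4 and Section 4.2]{zeh13}. In
Section \ref{relative} we remove both restrictions.

\begin{thm}
  \label{relrad}
  Suppose that $L$ is a torus, or that $n\geq3$ and $\pi_1(L)$ is not a
  free product of two non-trivial groups. Then $s(L)=c_B(L)$. For every
  Lagrangian torus we have $s(L)\leq4\,d(L)<\infty$, where $d(L)$ is the
  displacement energy.
\end{thm}


\section{Filling an empty ball\label{fill}}

In this section we show that the inside of an embedded sphere has room
for the ball. This step works in any ambient manifold, as long as the
sphere bounds a domain on which the symplectic form is exact.


\subsection{Hamiltonian isotopies\label{facts}}

Let $V$ be a connected symplectic manifold without boundary. We use two
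standard facts.
\begin{enumerate}
\item[(I)] Let $j_t$, $t\in[0,1]$, be a smooth family of symplectic
  embeddings of a star-shaped domain $X$ into $V$. Then
  $g\circ j_0=j_1$ near $X$ for some compactly supported
  symplectomorphism $g$ of $V$.
\item[(G)] Let $j_0$ and $j_1$ be symplectic embeddings of a
  neighbourhood of a point of $\R^{2n}$ into $V$. Then $g\circ j_0=j_1$
  near that point for some compactly supported symplectomorphism $g$ of
  $V$.
\end{enumerate}
For (I), note that the velocity field of $j_t$ is Hamiltonian near
$j_t(X)$ because $X$ is simply connected, and cut off the Hamiltonian.
For (G), take the point to be $0$. After a Hamiltonian isotopy we have
$j_0(0)=j_1(0)$. The germ $\psi=j_0^{-1}\circ j_1$ is joined to its
linear part by $t^{-1}\psi(tz)$, and the symplectic linear group is
connected. Now apply (I) to a small ball.


\subsection{Sides and volume\label{sides}}

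The first lemma is the helicity argument of \cite{zehzil13}.

\begin{lem}
  \label{helicity}
  Let $X\subset\R^{2n}$ be a domain with connected boundary, and let
  $\varphi$ be a symplectic embedding of $\partial X$ into $(V,\omega)$.
  Suppose that $\varphi(\partial X)=\partial W$ for a domain $W\subset V$
  on which $\omega$ is exact. Then $\vol(W)=\vol(X)$, and $\varphi$ maps
  the inner side of $\partial X$ to the inner side of $\partial W$.
\end{lem}

\begin{proof}
  Let $\lambda$ be a primitive of $\omega$ near $W$. The form
  $\varphi^*\lambda-\lambda_0$ is closed, and $\omega_0^{n-1}$ is exact
  because $n\geq2$. Hence
  \[
  \int_{\partial X}\varphi^*(\lambda\wedge\omega^{n-1})
  =\int_{\partial X}\lambda_0\wedge\omega_0^{n-1}
  =\int_X\omega_0^n>0.
  \]
  By Stokes's theorem the left hand side is $\pm\int_W\omega^n$,
  according to whether $\varphi\co\partial X\ra\partial W$ preserves or
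  reverses the boundary orientations. So it preserves them, and the
  volumes agree. Since $\varphi$ preserves the ambient orientations too,
  it respects the sides.
\end{proof}


\subsection{Extension up to the centre\label{centre}}

For a star-shaped domain $X$ we denote the interior of $(1+\varepsilon)X$
by $X_{\varepsilon}$.

\begin{lem}
  \label{punctured}
  In Lemma \ref{helicity} let $X$ be star-shaped.
  \begin{enumerate}
  \item[(i)] Any primitive of $\omega$ defined near $W$ can be changed in
    a collar of $\partial W$ to a primitive $\lambda$ with
    $\varphi^*\lambda=\lambda_0$ near $\partial X$.
  \item[(ii)] For any primitive $\lambda$ with this property and all
    small $\varepsilon>0$, the map $\varphi$ extends to an embedding
    $f\co X_{\varepsilon}\setminus\{0\}\ra V$ with $f^*\lambda=\lambda_0$
    and $f(X\setminus\{0\})\subset W$.
  \end{enumerate}
\end{lem}

\begin{proof}
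  (i) A collar of $\partial W$ is simply connected. On it the given
  primitive differs from $\varphi_*\lambda_0$ by the differential of a
  function. Cut this function off and subtract its differential.

  (ii) Let $Y$ be the Liouville vector field, $i_Y\omega=\lambda$. Near
  $\partial W$ it is the image of the vector field $\frac12z$, so by
  Lemma \ref{helicity} it points out of $W$. Its flow $\psi_t$ therefore
  exists on $W$ for $t\leq0$, and $\psi_t(W)\subset\Int W$ for $t<0$. Set
  $f=\varphi$ on $X_{\varepsilon}\setminus X$ and
  \begin{equation}
    \label{flowext}
    f(\rme^{t/2}z)=\psi_t\big(\varphi(z)\big)
    \qquad\text{for }z\in\partial X,\ t\leq0.
  \end{equation}
  Then $f=\varphi$ near $\partial X$. Near $\rme^{t/2}\partial X$ the map
  $f$ equals $z\mapsto\psi_t(\varphi(\rme^{-t/2}z))$. Thus $f$ is a local
  diffeomorphism, and $\psi_t^*\lambda=\rme^t\lambda$ gives
  $f^*\lambda=\lambda_0$. It is injective because backward flow lines do
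  not return to $\partial W$ and $f(X_{\varepsilon}\setminus X)$ is
  disjoint from $W$.
\end{proof}

Part (ii) is the familiar embedding of the negative half of the
symplectization into an exact filling, cf.\ \cite[Remark 2.3]{zeh13}. The
single point at which $f$ is undefined can be pushed out of $X$.

\begin{prop}
  \label{room}
  In Lemma \ref{helicity} let $X$ be star-shaped. Then $X$ embeds
  symplectically into every neighbourhood of $W$.
\end{prop}

\begin{proof}
  Take $\varepsilon$ so small that the image of $f$ lies in the given
  neighbourhood. Choose $q\in X_{\varepsilon}\setminus X$ and, by (G), a
  symplectomorphism $h$ of $X_{\varepsilon}$ with $h(q)=0$. Then
  $f\circ h$ is a symplectic embedding of the neighbourhood
  $X_{\varepsilon}\setminus\{q\}$ of $X$.
\end{proof}

This already deduces \cite[Theorem 1.1]{zeh13} from Gromov's inequality.
It also computes in many cases the {\bf spherical capacity} $s(V)$ of
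\cite{zehzil13}, which is the supremum of all $\pi r^2$ such that $S_r$
embeds symplectically into $V$.

\begin{cor}
  \label{sphcap}
  Let $V$ be an exact symplectic manifold without boundary such that
  $H_{2n-1}(V;\Z_2)=0$. Then $s(V)=c_B(V)$.
\end{cor}

\begin{proof}
  Every closed connected hypersurface in $V$ bounds a domain, so
  Proposition \ref{room} gives $s(V)\leq c_B(V)$. The opposite inequality
  follows by restricting embeddings of balls to smaller spheres.
\end{proof}

This covers cotangent bundles and Stein manifolds. Thin spherical shells
show that the homological assumption cannot be omitted.


\section{The Schoenflies theorem\label{schoen}}

This section contains the proofs of Theorems \ref{schoenflies} and
\ref{packing}.


\subsection{Summands\label{summands}}

Lemma \ref{punctured} shows that the inside of an embedded sphere is a
ball whose centre has been replaced by a compact set. Such a replacement
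can be made at other points as well.

\begin{defn}
  A {\bf summand} is a connected exact symplectic manifold
  $(P,\rmd\lambda)$ that contains $\R^{2n}\setminus\{0\}$ as an open
  subset on which $\lambda=\lambda_0$. The complement $K$ of this subset
  is the {\bf core}. We require that
  $K\cup(\overline{B_r}\setminus\{0\})$ is a domain with boundary $S_r$
  for some $r>0$.
\end{defn}

The Liouville flow of a summand is complete on $\R^{2n}\setminus\{0\}$.
The core is therefore invariant, and since it is compact the flow is
complete on $P$. Hence each dilation $z\mapsto sz$, $s>0$, extends to a
diffeomorphism
\[
\delta_s\co P\lra P
\qquad\text{with}\qquad
\delta_s^*\lambda=s^2\lambda.
\]
In particular, the requirement in the definition holds for all $r>0$.

Let $U\subset\R^{2n}$ be open and let $q\in U$. The {\bf sum} $U\#_qP$ is
the symplectic manifold obtained from $U\setminus\{q\}$ by attaching
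$K\cup(B_r\setminus\{0\})$, for small $r$, along the map $z\mapsto z+q$.
For example, $\R^{2n}\#_0P=P$. We say that the points of the core lie
{\bf over} $q$ and that all other points lie over themselves. In the same
way, summands can be attached at all points of a closed discrete subset
of $U$.

Consider two sums over the same set $U$, each with finitely many
summands. A symplectomorphism between them is
{\bf compactly supported} if it is the identity over the complement of a
compact subset of $U$ that contains all attaching points.

Summands can be moved and rescaled, also several at a time, as follows.
\begin{enumerate}
\item[(M)] A symplectomorphism $h\co U\ra U'$ that is a translation near
  $q$ induces a symplectomorphism $U\#_qP\ra U'\#_{h(q)}P$, given by the
  identity on the core.
\item[(S)] A map $D(z)=c+sz$, $s>0$, induces a diffeomorphism
  $U\#_qP\ra D(U)\#_{D(q)}P$, given by $\delta_s$ on the core. It
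  multiplies the symplectic form by $s^2$.
\end{enumerate}


\subsection{Cancellation\label{cancel}}

Let $X$ and $\varphi$ be as in Theorem \ref{schoenflies}, and let $W$ be
the inside of $\varphi(\partial X)$. By Lemma \ref{helicity} we can
exchange $X$ and $W$, gluing along collars by means of $\varphi$. This
yields two connected symplectic manifolds
\[
P=W\cup_{\varphi}(\R^{2n}\setminus X)
\qquad\text{and}\qquad
Q=X\cup_{\varphi}(\R^{2n}\setminus W).
\]
Both are exact by Lemma \ref{punctured}(i), and both agree with $\R^{2n}$
outside a compact set.

Lemma \ref{punctured}, applied to $\partial X\subset P$, extends the
inclusion of $\R^{2n}\setminus X$ to an embedding of
$\R^{2n}\setminus\{0\}$ into $P$. The primitive used there extends by
$\lambda_0$. This makes $P$ a summand. The part of $\R^{2n}\#_0P$ over
$X$ is $W$, and near $\partial X$ this identification is $\varphi$. The
same lemma, applied to a large round sphere in $Q$, makes $Q$ a summand
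without changing the coordinates near infinity.

\begin{prop}
  \label{normalform}
  For all $a\in\Int X$ and $b\in\R^{2n}\setminus X$ there is a compactly
  supported symplectomorphism
  \[
  F\co\R^{2n}\#_aP\#_bQ\lra\R^{2n}
  \]
  that equals $\varphi$ near $\partial X$.
\end{prop}

\begin{proof}
  The sets $\Int X$ and $\R^{2n}\setminus X$ are connected. By (G) and
  (M) we can move $a$ and $b$ within these sets, so it suffices to treat
  one pair $(a,b)$.

  Let $j\co X_{\varepsilon}\ra Q$ be the inclusion, which is given by
  $\varphi$ outside $X$. We first move $j$ away from the core of $Q$.
  Choose $q\in\R^{2n}\setminus\{0\}\subset Q$. By (G) there is a
  compactly supported symplectomorphism $h$ of $Q$ with $h(j(z))=z+q$ for
  $z$ near $0$. Choose $s\in(0,1)$ so small that this holds on
  $sX_{\varepsilon}$, with $z+q\neq0$ there. The maps
  \[
  j_t(z)=\delta_{1/t}\big(j(tz)\big),\qquad t\in[s,1],
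  \]
  are symplectic embeddings of $X_{\varepsilon}$ into $Q$, and $j_1=j$.
  By (I) there is a compactly supported symplectomorphism $g$ of $Q$ with
  $g\circ j=j_s$ near $X$. The compactly supported symplectomorphism
  $g'=\delta_{1/s}\circ h\circ\delta_s\circ g$ then satisfies
  \[
  g'\big(j(z)\big)=\delta_{1/s}\big(h(j(sz))\big)=z+q/s
  \qquad\text{for $z$ near $X$}.
  \]

  Set $b=-q/s$, so that $b\notin X$. Choose a compactly supported
  symplectomorphism of $\R^{2n}$ that is the translation by $b$ on an
  open ball containing $0$ and $X-b$. By (M) it induces a map from
  $Q=\R^{2n}\#_0Q$ to $\R^{2n}\#_bQ$. Composing it with $g'$ we obtain a
  compactly supported symplectomorphism
  \[
  G\co Q\lra\R^{2n}\#_bQ
  \qquad\text{with}\qquad
  G\big(j(z)\big)=z\quad\text{for $z$ near $X$}.
  \]

  Now take $a=0$. Over $\R^{2n}\setminus X$ define $F=G^{-1}$. The image
  of this part is $Q\setminus j(X)=\R^{2n}\setminus W$. Over $X$ let $F$
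  be the identification with $W$. Near $\partial X$ both definitions
  agree with $\varphi$, so they fit together.
\end{proof}

\begin{cor}
  \label{local}
  Let $U\subset\R^{2n}$ be an open ball, and let $a,b\in U$ be distinct.
  There is a compactly supported symplectomorphism $U\#_aP\#_bQ\ra U$.
\end{cor}

\begin{proof}
  Take a map $F$ as in Proposition \ref{normalform} and a closed ball
  that contains both attaching points and outside of which $F$ is the
  identity. Choose $D(z)=c+sz$ mapping this ball into $U$. By (S) the map
  $D\circ F\circ D^{-1}$ is defined, and it is symplectic because the two
  scaling factors cancel. This proves the claim for some pair $a',b'$.

  Apply (G) first in $U$ and then in the connected set
  $U\setminus\{a'\}$. This gives a compactly supported symplectomorphism
  of $U$ that sends $a$ to $a'$ and $b$ to $b'$ and is a translation near
  each of $a$ and $b$. The claim now follows from (M).
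\end{proof}

We call a map as in Corollary \ref{local} a {\bf cancellation} in $U$.


\subsection{Proof of Theorem \ref{schoenflies}\label{prfschoen}}

Following Mazur, we attach alternating sequences of the summands $P$ and
$Q$ and cancel them in pairs in two different ways. Let $\nu$ be the
outer unit normal of $X$ at $p$. For $\tau>0$ and $j=0,1,2,\ldots$ set
\[
t_j=2^{-j}\tau,
\qquad
q_j^{\pm}=p\pm t_j\nu.
\]
Let $U_j^{\pm}$ be the open ball with centre $p\pm\frac34t_j\nu$ and
radius $\frac13t_j$. Its points satisfy
\begin{equation}
  \label{cone}
  \tfrac5{12}t_j<\pm\langle z-p,\nu\rangle\leq|z-p|<\tfrac{13}{12}t_j.
\end{equation}
The only marked points in $U_j^{\pm}$ are therefore $q_j^{\pm}$ and
$q_{j+1}^{\pm}$. The balls with even index are pairwise disjoint, and so
are those with odd index. The family of all balls is locally finite in
$\R^{2n}\setminus\{p\}$.

By \eqref{cone} all balls lie in a closed double cone with vertex $p$
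that meets the tangent hyperplane of $\partial X$ only in $p$. We can
thus fix $\tau$ so small that the closure of each $U_j^-$ lies in
$\Int X$ and the closure of each $U_j^+$ lies in $\R^{2n}\setminus X$.

Form a sum $M$ over $\R^{2n}\setminus\{p\}$ by attaching
\[
P,Q,P,Q,\ldots\ \text{ at }\ q_0^-,q_1^-,q_2^-,\ldots
\qquad\text{and}\qquad
Q,P,Q,P,\ldots\ \text{ at }\ q_0^+,q_1^+,q_2^+,\ldots
\]
Over each ball $U_j^{\pm}$ there is one copy of $P$ and one of $Q$.
Choose cancellations $c_j^{\pm}$ in $U_j^{\pm}$ for $j=0,1$. The map
$D(z)=p+\frac14(z-p)$ sends $U_j^{\pm}$ to $U_{j+2}^{\pm}$ and respects
the type of the summands. Using (S) we define the remaining cancellations
by
\begin{equation}
  \label{selfsim}
  c_{j+2}^{\pm}=D\circ c_j^{\pm}\circ D^{-1}.
\end{equation}

The cancellations with even index, extended by the identity, remove all
summands. Those with odd index remove all but the two at $q_0^{\pm}$. We
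obtain symplectomorphisms
\[
\beta\co M\lra\R^{2n}\setminus\{p\}
\qquad\text{and}\qquad
\alpha\co M\lra\big(\R^{2n}\setminus\{p\}\big)\#_{q_0^-}P\#_{q_0^+}Q,
\]
respectively. Let $F$ be the map of Proposition \ref{normalform} for
$a=q_0^-$ and $b=q_0^+$. Define
\[
\Phi=F\circ\alpha\circ\beta^{-1}\quad\text{on }\R^{2n}\setminus\{p\},
\qquad
\Phi(p)=\varphi(p).
\]
Since $F(p)=\varphi(p)$, this is a compactly supported bijection of
$\R^{2n}$ that satisfies (ii). Both $\alpha$ and $\beta$ are the identity
near $\partial X\setminus\{p\}$, which gives (i).

Next we show that $\Phi$ is bi-Lipschitz. Put
$\Theta=\alpha\circ\beta^{-1}$. Each of $\alpha$ and $\beta^{-1}$ either
fixes a point or keeps it over one of the balls $U_j^{\pm}$. By
\eqref{cone} the distance to $p$ varies by a factor of less than $3$ on
such a ball. Hence
\[
\tfrac19|z-p|\leq|\Theta(z)-p|\leq9|z-p|
\]
for $z$ near $p$. It follows that $\Phi$ is continuous at $p$. Being a
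continuous bijection with compact support, it is a homeomorphism.

By \eqref{selfsim} we have $\Theta\circ D=D\circ\Theta$ on a small
punctured ball about $p$. There the derivative of $\Theta$ takes the same
value at $z$ and at $D(z)$. So it takes all its values on a compact
spherical shell and is bounded. As $F$ is smooth near $p$, the derivative
of $\Phi$ is bounded on $\R^{2n}\setminus\{p\}$. A symplectic matrix and
its inverse have the same norm, so the derivative of $\Phi^{-1}$ is
bounded on $\R^{2n}\setminus\{\varphi(p)\}$. Integration along line
segments shows that both maps are Lipschitz.

For (iii) we truncate the construction. Let $m\geq1$, and let $M_m$ be
the sum over $\R^{2n}$ with the above summands at $q_j^{\pm}$ for
$j\leq2m$ only. Let $O_m$ be the open ball of radius
$\frac{13}{12}t_{2m}$ about $p$. By \eqref{cone} it contains $U_j^{\pm}$
for $j\geq2m$ and is disjoint from $U_j^{\pm}$ for $j\leq2m-2$.

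Define $\alpha_m$ on $M_m$ by the maps $c_j^{\pm}$ with odd $j<2m$.
Define $\beta_m$ by the maps $c_j^{\pm}$ with even $j<2m$, together with
a cancellation in $O_m$ of $P$ at $q_{2m}^-$ against $Q$ at $q_{2m}^+$.
Then
\[
\Phi_m=F\circ\alpha_m\circ\beta_m^{-1}
\]
is a compactly supported symplectomorphism of $\R^{2n}$ that equals
$\Phi$ outside $O_m$. Consequently $\Phi_m(O_m)=\Phi(O_m)$. The diameter
of this set tends to zero, so $\Phi_m\ra\Phi$ uniformly.
\qed


\subsection{Proof of Theorem \ref{packing}\label{prfpack}}

Assume (i), and denote the insides by $W_1,\ldots,W_k$. Set $V_0'=V_0$
and $V_j'=\Int W_j$ for $j\geq1$. The domains $W_i$, $i\in C_j$, are
pairwise disjoint and lie in $V_j'$, so they have pairwise disjoint
neighbourhoods in $V_j'$. By Proposition \ref{room} the union
$\bigsqcup_{i\in C_j}X_i$ embeds symplectically into $V_j'$. For $j\geq1$
Theorem \ref{schoenflies} shows that $V_j'$ is symplectomorphic to $V_j$.
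This proves (ii).

Conversely, let $e_i\co X_i\ra V_j$, $i\in C_j$, be embeddings as in
(ii). Let $E_0$ be the inclusion of $V_0$, and define inductively
$E_i=E_j\circ e_i$ for $i\in C_j$. The hypersurfaces $E_i(\partial X_i)$
are pairwise disjoint. Their insides $E_i(X_i)$ lie in $V_0$ and are
nested as prescribed.
\qed

\medskip

The inside of a hypersurface in $B_{r_0}$ lies in $B_{r_0}$. Corollary
\ref{round} therefore follows from Theorem \ref{packing} and
\eqref{ballcrit}.


\subsection{A remark on the exceptional point\label{point}}

The embedding $\varphi$ extends to a symplectic embedding of the closed
domain $X$ if and only if there is a compactly supported
symplectomorphism $P\ra\R^{2n}$. Indeed, an extension identifies $W$ with
$X$ and hence $P$ with $\R^{2n}$. Conversely, the support of such a
symplectomorphism can be shrunk into $\Int X$ by (S), and then its
inverse extends $\varphi$.

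For $n=2$ such a symplectomorphism exists by Gromov's theorem. For
$n\geq3$ our argument only shows that $P$ has an inverse, in the sense of
Corollary \ref{local}. The smooth extension problem contains the question
whether the symplectization of every coorientation preserving
contactomorphism of the standard sphere agrees near infinity with a
symplectomorphism of $\R^{2n}$. We do not answer it here. By Theorem
\ref{packing} the answer has no effect on which packings exist.


\section{Hypersurfaces of arbitrary shape\label{shape}}

We turn to Theorem \ref{anyshape}. There is now no Liouville flow along
which to extend the embedding. Instead we exchange the insides for the
given domains and count lines in the resulting manifold, as in
\cite{grom85,mcd91}.


\subsection{Exchanging the insides\label{exchange}}

Let $W_i\subset B_R$ be the inside of the image of $\partial X_i$. By
Lemma \ref{helicity} we can replace each $W_i$ by $X_i$. This gives a
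connected symplectic manifold
\[
B'=\Big(B_R\setminus\bigcup_iW_i\Big)\cup\bigsqcup_iX_i
\qquad\text{with}\qquad
\vol(B')=\vol(B_R),
\]
which agrees with $B_R$ outside a compact set.

Identify $B_R$ with the complement of a hyperplane $H$ in $\C P^n$, where
lines have area $\pi R^2$. Then $N=B'\cup H$ is a closed connected
symplectic manifold that agrees with $\C P^n$ near $H$.

\begin{lem}
  \label{twoball}
  If closed balls of radii $r_1$ and $r_2$ embed symplectically and
  disjointly into $B'$, then $r_1^2+r_2^2<R^2$.
\end{lem}

\begin{proof}
  Let $A\in H_2(N)$ be the class of a line in $H$. It has area $\pi R^2$
  and satisfies $A\cdot H=1$ and $c_1(A)=n+1$. Thus the space of genus
  zero stable maps in the class $A$ with two point constraints has
  expected dimension zero.

  We use the following consequence of the deformation invariance of
  Gromov--Witten invariants \cite{fukono99}. Suppose that for one
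  compatible almost complex structure and one pair of points this space
  consists of a single embedded sphere and is cut out transversely. Then
  it is non-empty for every compatible almost complex structure and every
  pair of points.

  Choose a compatible almost complex structure that is standard near $H$,
  and choose two distinct points of $H$. Consider a stable map in the
  class $A$ through both. If none of its non-constant components were
  contained in $H$, positivity of intersections would give
  $A\cdot H\geq2$. So one of them lies in $H$, and it uses up the entire
  area. The stable map is therefore the line $u$ through the two points.
  We have
  \[
  u^*TN\cong\mathcal O(2)\oplus\mathcal O(1)^{n-1},
  \qquad\text{so}\qquad
  H^1\big(u^*TN\otimes\mathcal O(-2)\big)=0.
  \]
  This is the required transversality.

  Now enlarge the two balls slightly, keeping them disjoint, and choose a
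  compatible almost complex structure that is standard on both. There is
  a stable map of area $\pi R^2$ through the two centres. By Lelong's
  inequality its area in the $i$-th enlarged ball exceeds $\pi r_i^2$.
\end{proof}


\subsection{Proof of Theorem \ref{anyshape}\label{prfshape}}

A packing of $\bigsqcup_i\Int X_i$ by closed balls is also a packing of
$B'$. Its volume is at most $\sum_i\vol(W_i)<\vol(B_R)$. Together with
Lemma \ref{twoball} this gives the inequalities \eqref{ballcrit}. For
$n\geq3$ the balls therefore embed into $B_R$.

For $n=2$ we use the Gromov--McDuff theorem \cite[Theorem 9.4.2]{mcsa04}.
It concerns a connected minimal symplectic $4$-manifold in which the
complement of a compact set is identified symplectically with the
complement of a closed ball in $\R^4$. Such a manifold is
symplectomorphic to $\R^4$, by a map that equals the identification
outside any given neighbourhood of the compact set.

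Consider $B'\cup(\R^4\setminus B_R)$. After finitely many blow-downs it
becomes minimal, and then by the theorem large spheres enclose the
standard volume. They did so at the start, and each blow-down increases
the enclosed volume. Hence the manifold is already minimal, and the
theorem shows that $B'$ is symplectomorphic to $B_R$.

Finally, the hypothesis of Theorem \ref{anyshape} remains true for some
$R'<R$. Lemma \ref{twoball} for $R'$ gives
$c_B(\Int X_i)+c_B(\Int X_l)\leq\pi R'^2<\pi R^2$.
\qed


\section{Spheres relative to a Lagrangian submanifold\label{relative}}

It remains to establish Theorem \ref{relrad}. Let $L$ be as in that
theorem, and let $\varphi$ be a symplectic embedding of $S_r$ relative to
$L$. Denote the inside of $\varphi(S_r)$ by $W$.


\subsection{The simply connected side\label{side}}

The submanifold $L$ meets $\partial W$ transversely in the $(n-1)$-sphere
$\Lambda=\varphi(S_r\cap\R^n)$. Since $L$ and $\Lambda$ are connected, so
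are
\[
L_-=L\cap W
\qquad\text{and}\qquad
L_+=L\setminus\Int W.
\]

\begin{lem}
  \label{simply}
  $L_-$ is simply connected.
\end{lem}

\begin{proof}
  One of $L_{\pm}$ is simply connected. For $n\geq3$ this follows from
  $\pi_1(L)=\pi_1(L_-)*\pi_1(L_+)$. For $n=2$ it holds because a
  separating circle in the torus bounds a disc.

  Suppose that $L_+$ is simply connected. Form the summands $P$ and $Q$
  of Section \ref{cancel} for $X=\overline{B_r}$. Then
  \[
  L'=(\overline{B_r}\cap\R^n)\cup_{\varphi}L_+
  \]
  is a closed simply connected Lagrangian submanifold of $Q$. Choose a
  point $a\in\R^{2n}\setminus\{0\}\subset Q$ that does not lie on $L'$.
  Then $L'$ lies in $\R^{2n}\#_aP\#_0Q$, which is symplectomorphic to
  $\R^{2n}$ by Corollary \ref{local}. This contradicts Gromov's theorem
  \cite{grom85} that $\R^{2n}$ contains no closed exact Lagrangian
  submanifold.
\end{proof}


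\subsection{Proof of Theorem \ref{relrad}\label{prfrel}}

Let $\lambda$ be a primitive as in Lemma \ref{punctured}(i). Its
restriction to $L_-$ is exact by Lemma \ref{simply}. It vanishes near
$\Lambda$, because $\lambda_0$ vanishes on $T\R^n$. As $\Lambda$ is
connected, this restriction is the differential of a function that
vanishes near $\Lambda$. Extend the function with support in $\Int W$,
and subtract its differential from $\lambda$.

The new primitive vanishes on $TL_-$, so its Liouville vector field is
tangent to $L_-$. Formula \eqref{flowext} then shows that the extension
\[
f\co B_{r+\varepsilon}\setminus\{0\}\lra\R^{2n}
\]
of $\varphi$ is relative to $L$.

Let $q$ be the point of the $x_1$-axis with $x_1=r+\varepsilon/2$. Choose
a function $\chi$ with compact support in $B_{r+\varepsilon}$ that equals
$1$ near the segment from $0$ to $q$. The Hamiltonian $\chi y_1$ vanishes
on $\R^n$, so its flow preserves $\R^n$. Near the segment the flow is a
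translation along the $x_1$-axis. Thus some map $h$ of this flow sends
$q$ to $0$, and $f\circ h$ is an embedding of $B_r$ relative to $L$.
Hence $s(L)\leq c_B(L)$, and equality follows.

Borman and McLean \cite[Theorem 1.1]{bormcl14} proved that
$c_B(L)\leq4\,d(L)$ for every closed oriented displaceable Lagrangian
submanifold $L$ of a Liouville manifold, provided that $L$ admits a
metric of non-positive sectional curvature. This applies to all
Lagrangian tori in $\R^{2n}$ and gives the last assertion.
\qed


\end{document}
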